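\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}} \newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}} \newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}} \newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}} \newcommand{\cS}{\mathcal{S}}
\newcommand{\al}{\alpha} \newcommand{\ga}{\gamma} \newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon} \newcommand{\fy}{\varphi} \newcommand{\te}{\theta}
\newcommand{\s}{\sigma} \newcommand{\ka}{\kappa} \newcommand{\la}{\lambda}
\newcommand{\De}{\Delta} \newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial} \newcommand{\na}{\nabla} \newcommand{\I}{\infty}
\newcommand{\re}{\mathop{\mathrm{Re}}} \newcommand{\im}{\mathop{\mathrm{Im}}}
\newcommand{\lec}{\lesssim} \newcommand{\wt}{\widetilde}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}
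\newcommand{\EQN}[1]{\begin{equation*}\begin{split} #1 \end{split}\end{equation*}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Non-scattering for the 4D Zakharov system]{Failure of small energy scattering for the Zakharov system in the homogeneous energy space in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zakharov system in four dimensions is energy-critical, and its solutions of finite mass below the ground state are known to scatter. We show that scattering fails in the homogeneous energy space $\dot H^1\times L^2$, in contrast with the limiting cubic Schr\"odinger equation. There are smooth data of arbitrarily small energy for which almost all of the energy condenses at a single wave vector as $t\to\infty$. The Schr\"odinger data can also be taken small in $\dot H^\sigma$, for any given $\sigma>1/2$. Non-scattering data are dense in the whole region below the ground state.
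\end{abstract}

\maketitle

\section{Introduction and Main Results}
For an ion sound speed $\al>0$, the Zakharov system \cite{Zak}
\EQ{\label{eq:Zak0}
 i\dot u-\De u=nu,\qquad \ddot n/\al^2-\De n=-\De|u|^2,}
describes the interaction of a Langmuir wave $u:\R^{1+d}\to\C$ with an ion density fluctuation $n:\R^{1+d}\to\R$. In this paper $d=4$. In terms of $D:=\sqrt{-\De}$ and $N:=n-iD^{-1}\dot n/\al$, the system reads
\EQ{\label{eq:Zak}
 (i\p_t-\De)u=(\re N)u,\qquad (i\p_t+\al D)N=\al D|u|^2.}
Its conserved quantities include the mass $\|u\|_{L^2}^2$ and the energy
\EQ{
 E(u,N):=\int_{\R^4}|\na u|^2+\frac{|N|^2}{2}-(\re N)|u|^2\,dx.}
The energy is finite on the homogeneous energy space
\EQ{
 \cH:=\dot H^1(\R^4)\times L^2(\R^4),\qquad \|(u,N)\|_\cH^2:=\|\na u\|_{L^2}^2+\tfrac12\|N\|_{L^2}^2.}
The scaling $(u,N)\mapsto(\la u,\la^2N)(\la^2t,\la x)$ preserves this norm and replaces $\al$ by $\la\al$. We therefore put $\al=1$ unless stated otherwise.

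In the limit $\al\to\I$ one obtains the energy-critical equation
\EQ{\label{eq:NLS}
 i\dot u-\De u=|u|^2u,}
see \cite{SW,MN}. Its scattering theory does not involve the mass. Small data in $\dot H^1$ scatter \cite{CW}. So do all data in $\dot H^1$ below the ground state $Q:=(1+|x|^2/8)^{-1}$, by Kenig and Merle \cite{KM} in the radial case and by Dodson \cite{Dodson} in general. For \eqref{eq:Zak}, the corresponding static solution is $(Q,Q^2)$, and the region below it is the potential well
\EQ{
 \cW:=\{(u,N)\in\cH \mid E(u,N)<\Ga^2/2,\ \|N\|_{L^2}<\Ga\},\qquad \Ga:=\|Q^2\|_{L^2}.}
Note that $Q$ itself has infinite mass.

For \emph{finite} mass, the dynamics in $\cW$ are now known. Bejenaru, Guo, Herr and Nakanishi \cite{BGHN} proved scattering for small data in $H^s\times H^l$, including $H^1\times L^2$, together with continuity of the solution map uniformly in time. See also \cite{KaTs}, and \cite{GTV,CHN1} for the local theory. Guo and Nakanishi \cite{GN} proved scattering for radial data in $\cW$. Without symmetry, Candy, Herr and Nakanishi \cite{CHN2} obtained global existence in $\cW$. Candy \cite{Candy} reduced scattering to the non-existence of precompact solutions, and Candy and Nakanishi \cite{CN} recently completed the proof. All of these results require $u\in L^2$. The absence of a theory in $\cH$ is pointed out in \cite{Candy}. In \cite{CN} it is asked whether the finite mass assumption in the last step can be dropped, as it can for \eqref{eq:NLS}.

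We show that the scattering theorem does not extend to $\cH$, even for small data. To make the statement independent of any uniqueness theory, we use a weak notion of solution. An \emph{energy solution} with data $(u_0,N_0)\in\cW$ is a weakly continuous map $(u,N):[0,\I)\to\cH$ which takes these data, solves \eqref{eq:Zak} in the sense of distributions, and satisfies
\EQ{
 E(u(t),N(t))\le E(u_0,N_0),\qquad \|N(t)\|_{L^2}\le\Ga\qquad(t\ge0).}
Energy solutions exist for all data in $\cW$ (Lemma \ref{lem:exist}). Every solution in $C([0,\I);\cH)$ with data in $\cW$ that conserves the energy is an energy solution.

Let $e_1=(1,0,0,0)$, and let $\Pi_t$ be the Fourier projection onto the shrinking ball $\{|\xi+e_1|\le t^{-1/4}\}$. Our first main result is the following.

\begin{thm}\label{thm1}
Let $1/2<\s\le1$, $k\in\mathbb N$ with $k\ge1$, and $\e,\de\in(0,1)$. There exist $(u_0,N_0)\in\cW$, with $u_0\in\bigcap_{s\ge\s}\dot H^s$ and $N_0\in\cS(\R^4)$, such that
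\EQ{\label{eq:small}
 \|u_0\|_{\dot H^\s}+\|u_0\|_{\dot H^k}+\|N_0\|_{H^k}<\e,\qquad E_0:=E(u_0,N_0)>0,}
and every energy solution with these data satisfies
\EQ{\label{eq:cond}
 &\liminf_{t\to\I}\|\na\Pi_tu(t)\|_{L^2}^2\ge(1-\de)\frac{E_0}2,\qquad
 \liminf_{t\to\I}\tfrac12\|\Pi_tN(t)\|_{L^2}^2\ge(1-\de)\frac{E_0}2,\\
 &\limsup_{t\to\I}\|(1-\Pi_t)(u,N)(t)\|_\cH^2\le\de E_0.}
In particular, $e^{it\De}u(t)$ has no limit in $\dot H^1$, and $e^{-itD}N(t)$ has no limit in $L^2$, along any sequence $t\to\I$. The estimates \eqref{eq:cond} persist under sufficiently small perturbations of the data in $H^1\times L^2$.
\end{thm}

Since \eqref{eq:cond} concerns only the moduli of the Fourier transforms, no phase correction of the free propagators can restore convergence. Every weak limit of $(e^{it\De}u,e^{-itD}N)$ carries at most the fraction $\de$ of the energy.

Our second result shows that this behaviour occurs throughout the potential well.

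\begin{thm}\label{thm2}
There is a dense subset of $\cW$, in the topology of $\cH$, such that every energy solution with data in this subset satisfies
\EQN{
 \liminf_{t\to\I}\|\na\Pi_tu(t)\|_{L^2}>0,\qquad \liminf_{t\to\I}\|\Pi_tN(t)\|_{L^2}>0.}
In particular, neither component scatters.
\end{thm}

By \cite{CN}, the scattering data are dense in $\cW$ as well. Theorem \ref{thm1} also has a consequence for the usual solutions of finite mass.

\begin{cor}\label{cor3}
For every $\e>0$ there is a sequence of data in $\cW\cap(H^1\times L^2)$, of $\cH$ norm less than $\e$, which is Cauchy in $\cH$, while no subsequence of the corresponding solutions is Cauchy in $L^\I((0,\I);\cH)$.
\end{cor}

Thus the global solution map is not uniformly continuous for the energy norm on any ball around $0$. Scaling with large $\la$ makes the mass of any two of these solutions as small as we wish. Hence the solution maps from a small ball of $H^1\times L^2$ to $L^\I_t\cH$ have no modulus of continuity that is uniform as $\al\to\I$.

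The mechanism is the crossing of the dispersion relations $|\xi|^2$ and $|\xi|$ on the unit sphere. A very long Schr\"odinger wave $a$ converts the two types of waves near this sphere into each other. This is the interaction $(Nu)_{\al L}$ of \cite{BGHN}, which is not removed by the normal form and is estimated there by means of the mass. Write $x=(x_1,x')$, let $\De'$ be the Laplacian in $x'\in\R^3$, and put
\EQN{
 u\approx a+e^{i(t-x_1)}w,\qquad N\approx e^{i(t-x_1)}\nu.}
To leading order, the envelopes solve the linear system
\EQ{\label{eq:env}
 (i\p_t+i\p_1-\tfrac12\De')\nu=\bar aw,\qquad (i\p_t+2i\p_1-\De')w=\tfrac12a\nu.}

We construct an almost free wave $a$ for which \eqref{eq:env} traps a wave packet for all time. The packet is half sound and half Langmuir wave. It travels with speed $3/2$, between the two group velocities. At time $t$ it occupies a region of size roughly $t\times t^{1/2}\times t^{1/2}\times t^{1/2}$, and its frequency spread is roughly the reciprocal of this, so it tends to zero. Trapping requires $|a|$ to be slightly larger than $1/t$ on this region. The squared $\dot H^\s$ norm of such a piece of $a$ is about $t^{1/2-\s}$. This is summable over dyadic $t$ exactly when $\s>1/2$.

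The main point is that $a$ cannot be prescribed at will, since it has to solve the Schr\"odinger equation approximately. Nor can it be static, since a static coupling preserves the distribution of time frequencies of the packet. We use a family of transversal Gaussian beams whose focus $x_1=2t$ runs ahead of the packet. The coupling by $a$ is not integrable in time, so we do not treat it perturbatively. Instead, we keep it inside a relative energy, where only its time derivative causes an error.

Trapping by a slowly spreading potential is a known cause of incompleteness for linear Schr\"odinger equations with time-dependent potentials, going back to Yafaev \cite{Yaf}; see also \cite{DG}. In our case the trap is produced by the solution itself. Our packet is a semiclassical wave packet of the type used by Ralston \cite{Ral} and Hagedorn \cite{Hag}. The relative energy method is classical; see \cite{Daf}, and \cite{Str} for wave and Schr\"odinger equations.

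Several questions are left open. We do not decide the case $0<\s\le1/2$ or the radial case, and we do not prove uniqueness of energy solutions. The question in \cite{CN} is phrased for precompact solutions, and we do not decide whether those exist with infinite mass. Our results show that excluding them cannot lead to scattering in $\cH$.

Section \ref{sect:energy} treats energy solutions and the relative energy. We construct the guiding wave $a$ in Section \ref{sect:guide} and the trapped packet in Section \ref{sect:packet}. They are combined into an approximate solution in Section \ref{sect:app}, whose global stability is proved in Section \ref{sect:stab}. The main results are deduced in Section \ref{sect:proof}.

\section{Energy solutions and relative energy}\label{sect:energy}

\subsection{Notation and known results}
We write $\|\cdot\|_p$ for the $L^p(\R^4)$ norm and $\LR{f|g}:=\re\int f\bar g\,dx$. The space $\dot H^1$ consists of all $u\in L^4$ with $\na u\in L^2$. Pairs are denoted by $Z=(u,N)$. We put
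\EQN{
 \cX:=H^1\times L^2,\qquad \|(u,N)\|_\cX^2:=\|u\|_2^2+\|(u,N)\|_\cH^2.}
The sharp Sobolev inequality $\Ga\|u\|_4^2\le\|\na u\|_2^2$ gives
\EQ{\label{eq:coer}
 E(u,N)\ge(1-\Ga^{-1}\|N\|_2)\|\na u\|_2^2+\tfrac12\|N\|_2^2.}
With
\EQN{
 E_u(Z):=-\De u-(\re N)u,\qquad E_N(Z):=N-|u|^2,}
the derivative of $E$ at $Z$ in the direction $(r,m)$ is $2\LR{E_u(Z)|r}+\LR{E_N(Z)|m}$, and \eqref{eq:Zak} becomes
\EQ{\label{eq:Ham}
 \dot u=iE_u(Z),\qquad \dot N=iDE_N(Z).}

We use the following results on solutions of finite mass.

\begin{thm}\label{thm:known}
Let $Z(0)\in\cW\cap\cX$.
\begin{enumerate}
\item There is a unique solution $Z=(u,N)\in C(\R;\cX)$ with $u\in L^2_{t,loc}W^{1/2,4}_x$, and it conserves the energy \cite{CHN2}.
\item If $Z(0)\in H^5\times H^5$, then $Z\in C(\R;H^5\times H^5)$ \cite{CHN1}.
\item $(e^{it\De}u(t),e^{-itD}N(t))$ converges in $\cX$ as $t\to\I$ \cite{CN}.
\end{enumerate}
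\end{thm}

Parts (2) and (3) are not needed for Theorem \ref{thm1}.

\begin{lem}\label{lem:exist}
For all data $Z(0)\in\cW$ there exists an energy solution. Every energy solution is bounded in $\cH$ and satisfies $\|N(t)\|_2^2\le2E(Z(0))$.
\end{lem}

\begin{proof}
The bounds follow from \eqref{eq:coer}. For existence, choose $Z_j(0)\in\cW\cap\cX$ converging to $Z(0)$ in $\cH$, and let $Z_j=(u_j,N_j)$ be the solutions given by Theorem \ref{thm:known}. By continuity and \eqref{eq:coer}, they satisfy $\|N_j(t)\|_2^2\le2E(Z_j(0))$ and are uniformly bounded in $\cH$. Since $L^{4/3}\subset\dot H^{-1}$, their time derivatives are bounded in $\dot H^{-1}\times\dot H^{-1}$.

Hence, along a subsequence, $Z_j(t)$ converges weakly in $\cH$ for every $t$ to a weakly continuous $Z(t)$. Moreover $u_j(t)\to u(t)$ in $L^3_{loc}$, so $Z$ solves \eqref{eq:Zak}.

Fix $t$ and put $(v_j,M_j):=Z_j(t)-Z(t)$. Then $|v_j|^2\to0$ weakly in $L^2$, and therefore $\|u(t)v_j\|_2\to0$. Expanding, we get
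\EQN{
 &E(Z_j(t))=E(Z(t))+E(v_j,M_j)+o(1),\\
 &\|M_j\|_2^2=\|N_j(t)\|_2^2-\|N(t)\|_2^2+o(1).}
Thus $\|M_j\|_2<\Ga$ for large $j$, and then $E(v_j,M_j)\ge0$ by \eqref{eq:coer}. This gives $E(Z(t))\le E(Z(0))$.
\end{proof}

\subsection{Relative energy}
We call a pair $Z_a=(U,V)$ \emph{regular} on an interval $I$ if
\EQN{
 U\in C(I;\dot H^1),\qquad \na U,\ \dot U\in C(I;H^3),\qquad V\in C^1(I;H^3).}
Its \emph{errors} are
\EQ{\label{eq:FG}
 F:=(i\p_t-\De)U-(\re V)U,\qquad G:=(i\p_t+D)V-D|U|^2.}
For an energy solution $Z$, put $R=(r,m):=Z-Z_a$ and
\EQ{
 \cE:=\int|\na r|^2+\frac{|m|^2}2-(\re V)|r|^2-(\re m)\big(2\re(\bar Ur)+|r|^2\big)\,dx.}
If $r\in L^2$, then
\EQ{\label{eq:relcoer}
 \big|\cE-\|R\|_\cH^2\big|\le\Ga^{-1}\|m\|_2\|\na r\|_2^2+\|V\|_\I\|r\|_2^2+2\|U\|_\I\|m\|_2\|r\|_2.}

\begin{lem}\label{lem:rel}
Let $Z$ be an energy solution, let $Z_a$ be regular on $I=[t_0,t_1]\subset[0,\I)$, and let $r(t_0)\in L^2$. Then $r\in L^\I(I;H^1)$, and for $t\in I$,
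\EQ{\label{eq:mass}
 \|r(t)\|_2\le\|r(t_0)\|_2+\int_{t_0}^t\big(\|U\|_\I\|m\|_2+\|F\|_2\big)\,ds,}
\EQ{\label{eq:rel}
 \cE(t)-\cE(t_0)=E(Z(t))-E(Z(t_0))-\int_{t_0}^tJ\,ds,}
where
\EQ{\label{eq:J}
 |J|\le2\|\dot U\|_\I\|m\|_2\|r\|_2+\big|\LR{\dot V\mid|r|^2}\big|+C\big(\|\na F\|_2+\|G\|_2\big)\|R\|_\cH.}
The constant $C$ depends only on the $L^\I(I;\cH)$ norms of $Z$ and $Z_a$.
\end{lem}

\begin{proof}
Since $\dot u\in L^\I_t\dot H^{-1}$, we have $u(t)-u(t_0)\in\dot H^{-1}\cap\dot H^1\subset H^1$. Hence $r\in L^\I(I;H^1)$ and $\dot r\in L^\I(I;H^{-1})$. So $\|r\|_2^2$ is absolutely continuous, and \eqref{eq:mass} follows from
\EQN{
 (i\p_t-\De-\re N)r=(\re m)U-F.}

For \eqref{eq:rel}, write $\cE=E(Z)-K$, where
\EQN{
 K:=E(Z_a)+2\LR{E_u(Z_a)|r}+\LR{E_N(Z_a)|m}.}
Both $E_u(Z_a)$ and $E_N(Z_a)$ belong to $C^1(I;H^1)$, while $r$ and $m$ are Lipschitz in time with values in $H^{-1}$. Hence $K$ is absolutely continuous, and
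\EQN{
 J:=\dot K=2\LR{E_u(Z_a)|\dot u}+\LR{E_N(Z_a)|\dot N}+2\LR{\p_tE_u(Z_a)|r}+\LR{\p_tE_N(Z_a)|m}.}
Put
\EQN{
 d_u&:=E_u(Z)-E_u(Z_a)=-\De r-(\re V)r-(\re m)(U+r),\\
 d_N&:=E_N(Z)-E_N(Z_a)=m-2\re(\bar Ur)-|r|^2.}
We have $iE_u(Z_a)=\dot U+iF$ and $iDE_N(Z_a)=\dot V+iG$. By \eqref{eq:Ham} and the antisymmetry of $i$ and $iD$,
\EQN{
 \LR{E_u(Z_a)|\dot u}=-\LR{\dot U+iF|d_u},\qquad \LR{E_N(Z_a)|\dot N}=-\LR{\dot V+iG|d_N}.}
Now insert
\EQN{
 \p_tE_u(Z_a)=-\De\dot U-(\re V)\dot U-(\re\dot V)U,\qquad \p_tE_N(Z_a)=\dot V-2\re(\bar U\dot U).}
The terms that are linear in $R$ and contain neither $F$ nor $G$ cancel. What remains is
\EQN{
 J=2\LR{\dot U|(\re m)r}+\LR{\dot V\mid|r|^2}-2\LR{iF|d_u}-\LR{iG|d_N}.}
The H\"older and Sobolev inequalities give $\|d_u\|_{\dot H^{-1}}+\|d_N\|_2\le C\|R\|_\cH$, and \eqref{eq:J} follows.
\end{proof}

Energy solutions are only weakly continuous, so we need a substitute for the usual continuity argument.

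\begin{lem}\label{lem:boot}
Let $0<\rho_0<\rho_1$ and $\rho_*:=\frac12(\rho_1^2-\rho_0^2)^{1/2}$. Let $I$ be a closed interval with left endpoint $t_0$. Let $N:I\to L^2$ be weakly continuous with $\|N\|_2\le\rho_0$, let $V\in C(I;L^2)$, and put $m:=N-V$. Assume that $\|m(t_0)\|_2\le\rho_*$, and that for every $t\in I$,
\EQN{
 \sup_{t_0\le s\le t}\|m(s)\|_2\le\rho_1\implies\|m(t)\|_2\le\rho_*.}
Then $\|m\|_2\le\rho_*$ on $I$.
\end{lem}

\begin{proof}
Suppose that $\|m\|_2\le\rho_*$ on $[t_0,t_*)$, where $t_*\in I$. Then $\|m(t_*)\|_2\le\rho_*$, by weak continuity or, if $t_*=t_0$, by assumption. As $t\to t_*$,
\EQN{
 \|m(t)\|_2^2=\|N(t)\|_2^2-\|N(t_*)\|_2^2+\|m(t_*)\|_2^2+o(1)\le\rho_0^2+\rho_*^2+o(1).}
So $\|m\|_2\le\rho_1$ near $t_*$, and the assumed implication extends the bound $\|m\|_2\le\rho_*$ to a neighbourhood of $t_*$ in $I$.
\end{proof}

\section{The guiding wave}\label{sect:guide}
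From now on we fix $\s\in(1/2,1]$ and $\ga\in(0,1/100]$ such that
\EQ{\label{eq:gamma}
 \s(1-\ga)>\tfrac12+\tfrac72\ga.}
Implicit constants may depend on $\ga$. For $0<y<2$, let
\EQ{
 B(y):=c_0\,y^{1/2+\ga}(1-y/2)^{-3/2},}
where $c_0>0$ is chosen such that $B(3/2)=1$. Then
\EQ{\label{eq:B12}
 B_1:=B'(\tfrac32)=\frac{10+2\ga}3,\qquad B_2:=B''(\tfrac32)=B_1^2+\frac{52-4\ga}9.}
Define $c\in\R$ and $g(y):=c\ga y^{\ga-1}$ by the requirement
\EQN{
 g_0:=g(\tfrac32)=-\frac{3B_1}{4(1-\ga)}.}
With $\ka:=1-\ga/2$, this gives
\EQ{\label{eq:g12}
 g'(\tfrac32)=\tfrac12B_1,\qquad g''(\tfrac32)=-\tfrac23\ka B_1.}

For $x_1>0$, put
\EQ{\label{eq:b}
 b(t,x):=c_0\,x_1^{1/2+\ga}e^{icx_1^\ga}\,\tau^{-3/2}\exp\Big(-\frac{i|x'|^2}{4\tau}\Big),\qquad \tau:=t-\frac{x_1}2+ix_1^{1-\ga},}
using the principal branch of the power. For each fixed $x_1$, this is a Gaussian solution of $(i\p_t-\De')b=0$.

Let $\zeta\in C^\I(\R)$ vanish on $(-\I,1]$ and equal $1$ on $[2,\I)$. For $t\ge8$, the guiding wave is
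\EQ{\label{eq:a}
 a(t,x):=\sqrt2\,\zeta(x_1/t^{2/3})\,b(t,x).}
The cut-off removes the part of $b$ that lies far behind the packet, where dispersion in $x_1$ can no longer be neglected. Note that $a=\sqrt2\,b$ for $x_1\ge t$.

\begin{lem}\label{lem:a}
The pair $(a,0)$ is regular on $[8,\I)$. For $t\ge8$ and every $k\ge0$,
\EQ{\label{eq:aest}
 \|a\|_{W^{k,\I}}\lec t^{-9/10},\qquad \|\dot a\|_\I\lec t^{-3/2},\qquad \|a\|_{W^{1,3}}+\|\na a\|_{H^k}\lec t^{-1/7}.}
The error $F_a:=(i\p_t-\De)a$ satisfies
\EQ{\label{eq:Fa}
 \|F_a\|_2\lec t^{-4/5},\qquad \|\na F_a\|_2\lec t^{-9/8}.}
Moreover, for every $s\ge\s$ we have $a(t)\in\dot H^s$, and $\|a(t)\|_{\dot H^s}\to0$ as $t\to\I$.
\end{lem}

\begin{proof}
Let $x_1\ge1$, and put $\ell:=x_1^{1-\ga}=\im\tau$ and $\varsigma:=\ell^{1/2}|x'|/|\tau|$. The Gaussian in \eqref{eq:b} has modulus $e^{-\varsigma^2/4}$. We have $|\tau|\ge\ell$ and $|\p_1^k\tau|\lec\ell^{1-k}$ for $k\ge1$. Consequently, for $(j,k,\beta)\ne0$,
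\EQN{
 \big|\p_t^j\p_1^k\p_{x'}^\beta(|x'|^2/\tau)\big|\lec\LR{\varsigma}^2\ell^{-j-k-|\beta|/2}.}
Each derivative in $t$ or $x_1$ of the other factors in \eqref{eq:b} and \eqref{eq:a} also gains $\ell^{-1}$. Hence
\EQ{\label{eq:apt}
 |\p_t^j\p_1^k\p_{x'}^\beta a|\lec\ell^{-j-k-|\beta|/2}\,\mathfrak m\,\mathbf 1_{x_1\ge t^{2/3}},\qquad \mathfrak m:=x_1^{1/2+\ga}|\tau|^{-3/2}e^{-\varsigma^2/8},}
and the same bound holds for $b$ without the indicator function.

Distinguishing the cases $x_1\le t$ and $x_1>t$, we see that $|\tau|\gtrsim(t+x_1)^{1-\ga}$. Therefore
\EQ{\label{eq:m}
 \sup_{x'}\mathfrak m\lec(t+x_1)^{-1+5\ga/2},\qquad \int\mathfrak m^2\,dx'\lec x_1^{-1/2+7\ga/2}.}
It follows that
\EQN{
 &\|a\|_{W^{k,\I}}\lec t^{-1+5\ga/2},\qquad \|\dot a\|_\I\lec t^{-5/3+4\ga},\\
 &\|a\|_{W^{1,3}}^3\lec\int_1^\I(t+x_1)^{-1+5\ga/2}x_1^{-1/2+7\ga/2}\,dx_1\lec t^{-1/2+6\ga},\\
 &\|\na a\|_{H^k}^2\lec\int_{t^{2/3}}^\I x_1^{-3/2+9\ga/2}\,dx_1\lec t^{-1/3+3\ga}.}
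These imply \eqref{eq:aest}, since $\ga\le1/100$. In the same way, $\dot a$ and $\ddot a$ are bounded in every $H^k$, which gives the regularity.

Next, we have
\EQN{
 F_a=-\p_1^2a+\sqrt2\,i\,b\,\p_t[\zeta(x_1/t^{2/3})].}
By \eqref{eq:apt} and \eqref{eq:m}, the first term is $O(t^{-7/6+5\ga/2})$ in $H^1$. The second term is supported in $x_1\sim t^{2/3}$ and contains a factor $1/t$. Its $L^2$ norm is $O(t^{-5/6+7\ga/6})$, and that of its gradient is $O(t^{-7/6+3\ga/2})$. This proves \eqref{eq:Fa}.

Finally, decompose $a=\sum_La_L$ by a smooth dyadic partition of unity in $x_1\sim L\gtrsim t^{2/3}$. For integers $s\ge0$, and by interpolation for all $s\ge0$, \eqref{eq:apt} and \eqref{eq:m} give
\EQN{
 \|a_L\|_{\dot H^s}\lec L^{1/4+7\ga/4-s(1-\ga)/2}.}
For $s\ge\s$ the exponent is negative by \eqref{eq:gamma}. Summing over $L$ proves the last assertion.
\end{proof}

\section{The trapped wave packet}\label{sect:packet}
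In this section we solve \eqref{eq:env} up to an error that is integrable in time. Put
\EQN{
 L_1:=i\p_t+i\p_1-\tfrac12\De',\qquad L_2:=i\p_t+2i\p_1-\De'.}
We use the variables
\EQ{
 y:=\frac{x_1}t,\qquad h:=t^{-\ga/2},\qquad X_1:=\frac{y-3/2}{h},\qquad X':=\frac{x'}{\sqrt t},}
so that $dx=t^{5/2-\ga/2}dX$.

\subsection{A class of packets}
For $\mu\in\R$, let $\cP^\mu$ be the class of smooth functions $f$ on $[8,\I)\times\R^4$ which vanish unless $5/4\le y\le7/4$ and satisfy
\EQ{
 |\p_t^j\p_1^k\p_{x'}^\beta f|\lec t^{\mu-5/4+\ga/4}\,t^{-(1-\ga)(j+k)-|\beta|/2}\LR{X}^{-M}}
for all $j,k,\beta$ and $M$. If $f\in\cP^\mu$, then for every $k$,
\EQ{\label{eq:P}
 &\|f\|_{H^k}\lec t^\mu,\qquad \|f\|_{W^{k,\I}}\lec t^{\mu-5/4+\ga/4},\\
 &\dot f,\ \p_1f\in\cP^{\mu-1+\ga},\qquad \na_{x'}f\in\cP^{\mu-1/2}.}

For $5/4\le y\le7/4$, we can write
\EQ{\label{eq:bfact}
 tb=h^{-2}e^{i\te}\wt B(y,X',h),\qquad \te:=cx_1^\ga-\frac{|x'|^2}{4t-2x_1},}
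where, with $p:=1-y/2$ and $q:=y^{1-\ga}$,
\EQN{
 \wt B:=c_0\,y^{1/2+\ga}(p+ih^2q)^{-3/2}\exp\Big(\frac{i|X'|^2}{4p}-\frac{i|X'|^2}{4(p+ih^2q)}\Big).}
The function $\wt B$ is smooth up to $h=0$. The exponent in its definition has non-positive real part, so all derivatives of $\wt B$ are bounded by powers of $\LR{X'}$. Also, a derivative of $e^{i\te}$ in $t$ or $x_1$ gains $t^{-1+\ga}$, and a derivative in $x'$ gains $t^{-1/2}$, at the cost of powers of $\LR{X'}$. Hence
\EQ{\label{eq:aP}
 f\in\cP^\mu\implies e^{i\te}f\in\cP^\mu,\quad af,\ \bar af\in\cP^{\mu-1+\ga}.}

\subsection{Construction of the packet}

\begin{prop}\label{prop:packet}
There exist $\psi_1,\psi_2\in\cP^0$ such that $\|\psi_j(t)\|_2^2\to1/2$ as $t\to\I$ for $j=1,2$, and
\EQ{\label{eq:res}
 L_1\psi_1-\bar b\psi_2\in\cP^{-1-\ga/2},\qquad L_2\psi_2-b\psi_1\in\cP^{-1-\ga/2}.}
\end{prop}

\begin{proof}
\emph{Step 1: Change of variables.} Put $\eta:=-2g_0$, and define $\omega\in\R$ by
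\EQN{
 \tfrac32(1-\ga)\eta-\ga\omega=\eta+1.}
Note that $(1-\ga)\eta=\frac32B_1$. Let $\Theta:=t^\ga(\eta y+\omega)$. Then
\EQ{\label{eq:phases}
 &-t\p_t\Theta=h^{-2}(\eta+1)+\tfrac32h^{-1}B_1X_1,\qquad t\p_1\Theta=h^{-2}\eta,\\
 &t(\p_t+2\p_1)\te=2h^{-2}g(y),\qquad \sqrt t\,\na_{x'}\te=-\frac{X'}{2-y}.}
In the region $5/4\le y\le7/4$, we consider functions of the form
\EQ{\label{eq:ansatz}
 \wt\psi_1=t^{-5/4+\ga/4}e^{i\Theta}\Phi_1(t,X),\qquad \wt\psi_2=t^{-5/4+\ga/4}e^{i(\Theta+\te)}\Phi_2(t,X).}
Let $P_1:=-i\p_{X_1}$ and $P':=-i\na_{X'}$. Write $X\circ P:=(X\cdot P+P\cdot X)/2$, and put
\EQN{
 \cD:=\ka\,X_1\circ P_1+\tfrac12X'\circ P'.}
When applied to $t^{-5/4+\ga/4}\Phi(t,X)$, the operators $it\p_t$, $it\p_1$ and $-t\De'$ act on $\Phi$ as
\EQN{
 it\p_t+\tfrac32h^{-1}P_1+\cD,\qquad -h^{-1}P_1,\qquad |P'|^2,}
respectively. Together with \eqref{eq:bfact} and \eqref{eq:phases}, this gives
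\EQ{\label{eq:conj}
 t(L_1\wt\psi_1-\bar b\wt\psi_2)&=t^{-5/4+\ga/4}e^{i\Theta}\big(\cL_1\Phi_1-h^{-2}\overline{\wt B}\,\Phi_2\big),\\
 t(L_2\wt\psi_2-b\wt\psi_1)&=t^{-5/4+\ga/4}e^{i(\Theta+\te)}\big(\cL_2\Phi_2-h^{-2}\wt B\,\Phi_1\big),}
where
\EQN{
 \cL_1&=it\p_t+\cD+\tfrac12|P'|^2+h^{-1}\big(\tfrac12P_1+\tfrac32B_1X_1\big)+h^{-2},\\
 \cL_2&=it\p_t+\cD+\Big|P'-\frac{X'}{2-y}\Big|^2+h^{-1}\big(-\tfrac12P_1+\tfrac32B_1X_1\big)\\
 &\qquad+h^{-2}\big(1+2g_0-2g(y)\big).}

\emph{Step 2: Expansion in $h$.} We insert $y=3/2+hX_1$, and put $q_0:=(3/2)^{1-\ga}$. Taylor's formula and \eqref{eq:g12} give
\EQN{
 h^{-2}\wt B&=h^{-2}+h^{-1}B_1X_1+\tfrac12B_2X_1^2-4q_0|X'|^2-6iq_0+O(h),\\
 2h^{-2}(g_0-g(y))&=-h^{-1}B_1X_1+\tfrac23\ka B_1X_1^2+O(h),\\
 (2-y)^{-1}&=2+O(h).}
Here $O(h)$ stands for $h$ times a smooth function of $(h,X)$ on $\{0\le h\le1,\ |hX_1|\le1/4\}$, all of whose derivatives are bounded by powers of $\LR X$. Let
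\EQN{
 \Sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
 \Sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
 \Sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.}
Then the operator acting on $\Phi=(\Phi_1,\Phi_2)$ in \eqref{eq:conj} equals
\EQ{\label{eq:exp}
 it\p_t+h^{-2}M_0+h^{-1}M_1+M_2,}
up to a differential operator in $X$ with coefficients $O(h)$, where
\EQN{
 M_0&=1-\Sigma_1,\qquad M_1=B_1X_1M_0+\Lambda\Sigma_3,\qquad \Lambda:=\tfrac12(P_1+B_1X_1),\\
 M_2&=\cD+\begin{pmatrix}\frac12|P'|^2&0\\0&|P'-2X'|^2+\frac23\ka B_1X_1^2\end{pmatrix}\\
 &\qquad+\big(4q_0|X'|^2-\tfrac12B_2X_1^2\big)\Sigma_1+6q_0\Sigma_2.}

Let $e_\pm:=(1,\pm1)^T/\sqrt2$. Then $M_0e_+=0$, $M_0e_-=2e_-$ and $\Sigma_3e_\pm=e_\mp$. Denote the scalar operators $e_\pm^TM_2e_+$ by $M_{\pm}$. We take
\EQ{\label{eq:Phi}
 \Phi=t^{i\la}\big(\fy\,e_++h\fy_1e_-+h^2\fy_2e_-\big),}
with $\la\in\R$ and $\fy\in\cS(\R^4)$ to be chosen, and
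\EQN{
 \fy_1:=-\tfrac12\Lambda\fy,\qquad \fy_2:=-B_1X_1\fy_1-\tfrac12M_-\fy.}
Apply \eqref{eq:exp} to $\Phi$, and recall that $t\p_th=-\ga h/2$. The term of order $h^{-2}$ vanishes since $M_0e_+=0$. The term of order $h^{-1}$ is $(2\fy_1+\Lambda\fy)e_-=0$. The term of order $h^0$ is
\EQN{
 (M_+\fy+\Lambda\fy_1-\la\fy)e_++(2\fy_2+2B_1X_1\fy_1+M_-\fy)e_-=(H-\la)\fy\,e_+,}
where $H:=M_+-\frac12\Lambda^2$. So we need an eigenfunction of $H$.

\emph{Step 3: The effective Hamiltonian.} We have $H=H_1+H'$, where
\EQN{
 H_1&=\ka\,X_1\circ P_1-\tfrac18(P_1+B_1X_1)^2+\big(\tfrac13\ka B_1-\tfrac12B_2\big)X_1^2,\\
 H'&=\tfrac12X'\circ P'+\tfrac14|P'|^2+\tfrac12|P'-2X'|^2+4q_0|X'|^2.}
Completing the squares gives
\EQ{\label{eq:osc}
 H_1&=-\tfrac18\big(P_1+(B_1-4\ka)X_1\big)^2-\Omega X_1^2,\qquad \Omega:=\tfrac23\ka B_1+\tfrac12B_2-2\ka^2,\\
 H'&=\tfrac34|P'-X'|^2+\big(\tfrac54+4q_0\big)|X'|^2.}
By \eqref{eq:B12} we have $B_2>11$, and so $\Omega>0$. Thus, after conjugation by quadratic phases, both $-H_1$ and $H'$ are harmonic oscillators. In particular,
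\EQN{
 \fy(X):=C\exp\Big(-\big(\sqrt{8\Omega}+i(B_1-4\ka)\big)\frac{X_1^2}2-\Big(\sqrt{\frac{5+16q_0}3}-i\Big)\frac{|X'|^2}2\Big)}
satisfies $H\fy=\la\fy$ with some $\la\in\R$. We choose $C$ such that $\|\fy\|_{L^2_X}=1$.

\emph{Step 4: Conclusion.} Let $\chi\in C_0^\I((5/4,7/4))$ equal $1$ near $3/2$. Put $\psi_j:=\chi(y)\wt\psi_j$, with $\wt\psi_j$ given by \eqref{eq:ansatz} and \eqref{eq:Phi}.

Suppose that $\Psi(h,X)$ is smooth on $\{0\le h\le1,\ |hX_1|\le1/4\}$, and that all its derivatives are rapidly decreasing in $X$. By the chain rule,
\EQN{
 \chi(y)\,t^{-5/4+\ga/4+i\la}e^{i\Theta}\Psi\in\cP^0.}
Together with \eqref{eq:aP}, this shows that $\psi_j\in\cP^0$. By Steps 2 and 3, the two brackets on the right of \eqref{eq:conj} have the form $ht^{i\la}\Psi$. So they contribute elements of $\cP^{-1-\ga/2}$ to \eqref{eq:res}. The terms with a derivative on $\chi$ are supported in $|X_1|\gtrsim1/h$, and so they belong to $\cP^\mu$ for every $\mu$. Finally, $\|\psi_j\|_2^2\to\frac12\|\fy\|_{L^2_X}^2=\frac12$ by \eqref{eq:Phi}.
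\end{proof}

\section{The approximate solution}\label{sect:app}
Fix an amplitude $A>0$, and put
\EQN{
 z:=e^{i(t-x_1)},\qquad \nu:=\sqrt2A\psi_1,\qquad w:=A\psi_2.}
Since $a=\sqrt2\,b$ on the support of $\psi_j$, Proposition \ref{prop:packet} gives
\EQ{\label{eq:res2}
 L_1\nu-\bar aw\in\cP^{-1-\ga/2},\qquad L_2w-\tfrac12a\nu\in\cP^{-1-\ga/2}.}
The non-resonant products $\bar za\bar\nu$ and $\bar za\bar w$ are not integrable in time either. We remove them by the normal form corrections
\EQN{
 w_1:=\tfrac14a\bar\nu\in\cP^{-1+\ga},\qquad \nu_1:=\tfrac12a\bar w\in\cP^{-1+\ga}.}
For $t\ge8$, our approximate solution is $Z_*=(U_*,V_*)$, where
\EQ{\label{eq:Zstar}
 U_*:=a+zw+\bar zw_1,\qquad V_*:=z\nu+\bar z\nu_1.}
It is regular by Lemma \ref{lem:a} and \eqref{eq:P}. Let $F_*$ and $G_*$ be its errors \eqref{eq:FG}.

\begin{prop}\label{prop:app}
For $t\ge8$, with constants depending on $A$, we have
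\EQ{\label{eq:sup}
 \|U_*\|_{W^{1,\I}}\lec t^{-9/10},\qquad \|V_*\|_{W^{1,\I}}+\|\dot U_*\|_\I+\|\dot V_*\|_\I\lec t^{-31/25},}
\EQ{\label{eq:Vt}
 \dot V_*=\p_1Y+Y_0\quad\text{with}\quad\|Y\|_\I\lec t^{-31/25},\quad\|Y_0\|_\I\lec t^{-3/2},}
\EQ{\label{eq:err}
 \|F_*\|_2\lec t^{-4/5},\qquad \|\na F_*\|_2+\|G_*\|_2\lec t^{-1-\ga/2}.}
Moreover, $\|U_*-a\|_{H^k}+\|V_*\|_{H^k}\le C_kA$ for every $k$, with $C_k$ independent of $A$. As $t\to\I$,
\EQ{\label{eq:lim}
 &\|Z_*-(zw,z\nu)\|_\cH+\|U_*\|_4\to0,\\
 &\|\na(zw)\|_2^2\to A^2/2,\qquad \tfrac12\|z\nu\|_2^2\to A^2/2.}
\end{prop}

\begin{proof}
The bound \eqref{eq:sup}, the $H^k$ bounds and \eqref{eq:lim} follow from \eqref{eq:aest}, \eqref{eq:P} and Proposition \ref{prop:packet}, since $5/4-\ga/4\ge31/25$. For \eqref{eq:Vt}, note that $\dot V_*=zf_++\bar zf_-$ with $f_\pm\in\cP^0$, and use
\EQN{
 z^{\pm1}f=\pm i\p_1(z^{\pm1}f)\mp iz^{\pm1}\p_1f.}

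To estimate $F_*$, we use the identities
\EQN{
 (i\p_t-\De)(zf)&=z(L_2f-\p_1^2f),\\
 (i\p_t-\De)(\bar zf)&=\bar z(2f+i\dot f-2i\p_1f-\De f).}
Since $\re(z\nu)a=\frac12za\nu+2\bar zw_1$, they give
\EQN{
 F_*&=F_a+z(L_2w-\tfrac12a\nu)-z\p_1^2w+\bar z(i\dot w_1-2i\p_1w_1-\De w_1)\\
 &\qquad-\re(z\nu)(zw+\bar zw_1)-\re(\bar z\nu_1)U_*.}
The first term is estimated in \eqref{eq:Fa}. By \eqref{eq:res2}, \eqref{eq:P} and \eqref{eq:sup}, the $H^1$ norms of the other five terms are at most a constant times
\EQN{
 t^{-1-\ga/2},\qquad t^{-2+2\ga},\qquad t^{-2+2\ga},\qquad t^{-31/25},\qquad t^{-19/10+\ga},}
respectively. This proves the bounds on $F_*$.

For $G_*$, we use the following expansions, which hold uniformly on $\R^4$:
\EQN{
 |\xi-e_1|=1-\xi_1+\tfrac12|\xi'|^2+O(|\xi|^3),\qquad |\xi\pm e_1|=1+O(|\xi|).}
By Plancherel's theorem and \eqref{eq:P}, they imply that in $L^2$
\EQN{
 &(i\p_t+D)(z\nu)=zL_1\nu+O(t^{-3/2}),\\
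 &D(z^{\pm1}f)=z^{\pm1}f+O(t^{-3/2+\ga})\qquad(f\in\cP^{-1+\ga}).}
Hence, by \eqref{eq:res2} and since $2\nu_1=a\bar w$,
\EQN{
 (i\p_t+D)V_*=D(z\bar aw+\bar za\bar w)+O(t^{-1-\ga/2})\quad\text{in }L^2.}
The remaining part of $|U_*|^2$ is
\EQN{
 |a|^2+|w|^2+2\re\big(z\bar w_1(a+zw)\big)+|w_1|^2.}
By \eqref{eq:aest}, we have $\|\na|a|^2\|_2\lec t^{-9/10-1/7}\le t^{-1-\ga/2}$. By \eqref{eq:aest} and \eqref{eq:P}, the other three terms are $O(t^{-31/25})$ in $H^1$. This proves the bound on $G_*$.
\end{proof}

\section{Global stability}\label{sect:stab}
We now show that true solutions follow $Z_*$ for all time, also in the presence of a scattering solution of finite mass. The remainder stays small in $\cH$. Its mass is allowed to grow, but slowly enough to be compensated by the decay of the packet.

\begin{prop}\label{prop:stab}
Let $Z^0$ be the solution given by Theorem \ref{thm:known} for data in $\cW\cap(H^5\times H^5)$, possibly zero. Let $A>0$ satisfy $E(Z^0)+A^2<\Ga^2/2$, and let $\de>0$. Then there exist $\de_0>0$ and $T_0\ge8$ with the following property. If $T\ge T_0$ and
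\EQ{\label{eq:data}
 \|Z(0)-Z^0(0)-Z_*(T)\|_\cX\le\de_0,}
then $Z(0)\in\cW$, and every energy solution $Z$ with these data satisfies
\EQ{\label{eq:stab}
 \sup_{t\ge0}\|Z(t)-Z^0(t)-Z_*(t+T)\|_\cH\le\de.}
\end{prop}

\begin{proof}
Write $Z^0=(U^0,V^0)$. By \eqref{eq:sup} and \eqref{eq:lim}, $Z_*(T)$ tends to $0$ weakly in $\cH$ as $T\to\I$, and $\|U_*(T)\|_4+\|V_*(T)\|_\I\to0$. Hence
\EQ{\label{eq:Elim}
 &E(Z^0(0)+Z_*(T))\to E(Z^0)+A^2,\\
 &\|V^0(0)+V_*(T)\|_2^2\to\|V^0(0)\|_2^2+A^2\le2E(Z^0)+A^2.}
Fix $\rho_0<\rho_1<\Ga$ with $\rho_0^2>2(E(Z^0)+A^2)$. If $T$ is large and $\de_0$ is small, then $Z(0)\in\cW$. By Lemma \ref{lem:exist} and \eqref{eq:coer}, $\|N(t)\|_2\le\rho_0$, and $\|Z(t)\|_\cH$ is bounded in terms of $\rho_0$.

Let $\rho_*$ be as in Lemma \ref{lem:boot}. We may assume that $\de\le\min(1,\rho_*/2)$. Put
\EQN{
 c_1:=1-\rho_1/\Ga,\qquad \de_1:=\sqrt{c_1}\,\de/10.}
Since $Z^0$ scatters, there is a free solution $Z^1=(U^1,V^1)$, whose data have Fourier transforms in $C_0^\I(\R^4\setminus\{0\})$, such that
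\EQ{\label{eq:Z1}
 \|Z^0(t)-Z^1(t)\|_\cX\le2\de_1\qquad(t\ge t_1)}
for all sufficiently large $t_1\ge1$. We will choose $t_1$ first, and then $T_0$ and $\de_0$.

\emph{Step 1: Large times.} On $[t_1,\I)$ we use the regular pair
\EQN{
 Z_a=(U,V):=Z^1(t)+Z_*(t+T).}
The constants in this step may depend on $Z^1$, $A$ and $\rho_0$, but not on $t_1$ or $T$. For $2\le p\le\I$ and every $k$, the standard dispersive estimates give
\EQN{
 \|U^1\|_{W^{k,p}}\lec t^{-2(1-2/p)},\qquad \|V^1\|_{W^{k,p}}\lec t^{-\frac32(1-2/p)},}
and the same bounds hold for the time derivatives. Hence $(U,V)$ satisfies \eqref{eq:sup} and \eqref{eq:Vt}, with $\dot V^1$ included in $Y_0$.

The errors of $Z_a$ are
\EQN{
 F&=F_*-(\re V^1)(U^1+U_*)-(\re V_*)U^1,\\
 G&=G_*-D\big(|U^1|^2+2\re(\overline{U^1}U_*)\big),}
where the starred functions are evaluated at time $t+T$. The products containing $a$ are bounded by
\EQN{
 \|(\re V^1)a\|_{H^1}+\|\overline{U^1}a\|_{H^1}\lec\big(\|V^1\|_{W^{1,6}}+\|U^1\|_{W^{1,6}}\big)\|a\|_{W^{1,3}}\lec t^{-8/7}.}
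In each of the other products, one factor is $O(t^{-3/2})$ in $W^{1,\I}$ and the other is bounded in $H^1$. So $F$ and $G$ satisfy \eqref{eq:err} as well.

Let $R=(r,m)=Z-Z_a$, and suppose for the moment that
\EQ{\label{eq:hyp}
 \|R(t_1)\|_\cX\le3\de_1,\qquad E(Z(0))-E(Z(t_1))\le\de_1^2.}
Since $R$ is bounded in $\cH$, \eqref{eq:mass} gives
\EQ{\label{eq:rmass}
 \|r(t)\|_2\lec1+\int_{t_1}^t\big(s^{-9/10}+s^{-4/5}\big)\,ds\lec t^{1/5}.}
By \eqref{eq:Vt} and integration by parts,
\EQN{
 \big|\LR{\dot V\mid|r|^2}\big|\le2\|Y\|_\I\|r\|_2\|\na r\|_2+\|Y_0\|_\I\|r\|_2^2.}
Therefore \eqref{eq:J} yields
\EQN{
 |J(t)|\lec t^{-31/25+1/5}+t^{-3/2+2/5}+t^{-1-\ga/2}\lec t^{-1-\ga/2}.}
By \eqref{eq:sup} and \eqref{eq:rmass}, the last two terms in \eqref{eq:relcoer} are $O(t^{-1/2})$. Hence, at any time $t\ge t_1$ at which $\|m(t)\|_2\le\rho_1$, we deduce from \eqref{eq:relcoer}, \eqref{eq:rel} and $E(Z(t))\le E(Z(0))$ that
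\EQN{
 c_1\|R(t)\|_\cH^2\le2\|R(t_1)\|_\cH^2+E(Z(0))-E(Z(t_1))+C_1t_1^{-\ga/2}.}

Now fix $t_1$ so large that \eqref{eq:Z1} holds and $C_1t_1^{-\ga/2}\le\de_1^2$. Then $c_1\|R(t)\|_\cH^2\le20\de_1^2$. This gives $\|R(t)\|_\cH\le\de/2$, and in particular $\|m(t)\|_2\le\rho_*$. By Lemma \ref{lem:boot}, these bounds hold for all $t\ge t_1$. Together with \eqref{eq:Z1}, this proves \eqref{eq:stab} on $[t_1,\I)$, assuming \eqref{eq:hyp}.

\emph{Step 2: Bounded times.} On $[0,t_1]$ we use instead the regular pair
\EQN{
 Z_a=(U,V):=Z^0(t)+Z_*(t+T).}
Constants may now depend on $t_1$ and $Z^0$, but not on $T$. The functions $U$, $V$, $\dot U$ and $\dot V$ are bounded in $L^\I$. Since $Z^0$ is an exact solution, \eqref{eq:sup} and \eqref{eq:err} show that the errors of $Z_a$ satisfy
\EQN{
 \e_T:=\sup_{0\le t\le t_1}\big(\|F\|_{H^1}+\|G\|_2\big)\to0\qquad(T\to\I).}

Let $R=(r,m)=Z-Z_a$ again. Then \eqref{eq:mass}, \eqref{eq:J} and \eqref{eq:data} give
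\EQN{
 \|r(t)\|_2^2\lec\de_0^2+\e_T^2+\int_0^t\|R\|_\cX^2\,ds,\qquad |J|\lec\|R\|_\cX^2+\e_T^2.}
By \eqref{eq:relcoer} we have $|\cE|\lec\|R\|_\cX^2$. As long as $\|m\|_2\le\rho_1$, we also have
\EQN{
 \tfrac12c_1\|R\|_\cH^2\le\cE+C\|r\|_2^2.}
So \eqref{eq:rel}, the energy inequality and Gronwall's lemma give
\EQN{
 \|R(t)\|_\cX\lec\de_0+\e_T.}
If $\de_0+\e_T$ is small, Lemma \ref{lem:boot} extends this bound to all of $[0,t_1]$. Using \eqref{eq:rel} once more, we obtain
\EQN{
 E(Z(0))-E(Z(t_1))\lec(\de_0+\e_T)^2.}

Thus, for small $\de_0$ and large $T_0$, we have $\|R\|_\cX\le\de_1$ on $[0,t_1]$, and the energy drops by at most $\de_1^2$ between the times $0$ and $t_1$. This proves \eqref{eq:stab} on $[0,t_1]$. In view of \eqref{eq:Z1}, it also proves \eqref{eq:hyp}.
\end{proof}

\section{Proof of the main results}\label{sect:proof}
We first locate the solutions of Proposition \ref{prop:stab} in frequency. Multiplication by $z$ moves the frequency $0$ to $-e_1$. Hence, for fixed $T$, \eqref{eq:P} gives
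\EQN{
 \|(1-\Pi_t)(zw,z\nu)(t+T)\|_\cH\lec t^{1/4}\big(\|\na w(t+T)\|_{H^1}+\|\na\nu(t+T)\|_2\big)\lec t^{-1/4}.}
The projections $\Pi_t$ commute with the free propagators and tend to $0$ strongly. So $\Pi_tZ^0(t)\to0$ in $\cH$, because $Z^0$ scatters. Combining these two facts with \eqref{eq:lim} and \eqref{eq:stab}, we obtain
\EQ{\label{eq:final}
 &\liminf_{t\to\I}\|\na\Pi_tu(t)\|_2\ge\frac A{\sqrt2}-\de,\qquad \liminf_{t\to\I}\frac{\|\Pi_tN(t)\|_2}{\sqrt2}\ge\frac A{\sqrt2}-\de,\\
 &\limsup_{t\to\I}\|(1-\Pi_t)(Z(t)-Z^0(t))\|_\cH\le\de.}

\begin{proof}[Proof of Theorem \ref{thm1}]
Given $\s$, fix $\ga$ as in \eqref{eq:gamma}. Take $Z^0=0$ and $(u_0,N_0):=Z_*(T)$. Then $N_0\in\cS(\R^4)$, and $u_0\in\dot H^s$ for all $s\ge\s$.

By Lemma \ref{lem:a} and Proposition \ref{prop:app}, the norm in \eqref{eq:small} is at most $CA+o(1)$ as $T\to\I$, with $C$ independent of $A$. Fix $A>0$ so small that $CA<\e/2$ and $A^2<\Ga^2/2$. Apply Proposition \ref{prop:stab} with $\de A/10$ in place of $\de$. By \eqref{eq:Elim}, we can take $T$ so large that \eqref{eq:small} holds and $|E_0-A^2|<\de A^2/2$. Then \eqref{eq:final} implies \eqref{eq:cond}. This applies to all data satisfying \eqref{eq:data}, which gives the assertion on perturbations.

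If $e^{it\De}u(t)$ converged in $\dot H^1$ along a sequence $t\to\I$, then $\na\Pi_tu(t)$ would tend to $0$ in $L^2$ along that sequence. This contradicts \eqref{eq:cond}. The same argument applies to $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The set $\cW$ is open in $\cH$, and Schwartz data are dense in it. Let $Z^0(0)\in\cW$ be such data. Let $A>0$ be arbitrarily small, with $E(Z^0)+A^2<\Ga^2/2$, and apply Proposition \ref{prop:stab} with $\de=A/2$. For large $T$, the data $Z^0(0)+Z_*(T)$ belong to $\cW$, and by \eqref{eq:lim} they lie within distance $2A$ of $Z^0(0)$ in $\cH$. Both lower bounds in \eqref{eq:final} are positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $Z(0)$ be given by Theorem \ref{thm1}, with $\|Z(0)\|_\cH<\e$. Choose $Z_j(0)\in\cW\cap\cX$ of $\cH$ norm less than $\e$, converging to $Z(0)$ in $\cH$. By Theorem \ref{thm:known}, the corresponding solutions $Z_j$ are global and scatter. Hence $\Pi_tZ_j(t)\to0$ in $\cH$ as $t\to\I$, for each $j$.

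Suppose that a subsequence converges in $L^\I((0,\I);\cH)$. Its limit $Z$ is then an energy solution with data $Z(0)$, and $\Pi_tZ(t)\to0$ in $\cH$. This contradicts \eqref{eq:cond}.
\end{proof}

\end{document}
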